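\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\re}{Re}

\theoremstyle{definition}\newtheorem{definition}{Definition}
\newtheorem{remark}[definition]{Remark}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{example}[definition]{Example}
\theoremstyle{remark}\newtheorem*{terminology}{Terminology}
\newtheorem*{subject}{2020 Mathematics Subject Classification}
\newtheorem*{keywords}{Keywords}

\title{Opers with conjugate monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two $\PGL_n$-opers on a compact Riemann surface are equal as soon as their monodromy representations are complex conjugate to each other. The same holds for the adjoint groups of types $B$, $C$ and $G_2$, and for differential operators with regular singularities whose exponents agree and have real parts less than $1$ apart. In the compact case we also show that a self-conjugate monodromy lies in $\PGL_n(\mathbb{R})$, and we extend the transversality theorem of Faltings to all $n$.
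\end{abstract}

\begin{subject}
14H60; 34M35; 30F10; 14D24
\end{subject}

\begin{keywords}
oper, monodromy, real structure, projective structure, analytic Langlands correspondence
\end{keywords}

\section*{Introduction}

This paper compares holomorphic and antiholomorphic linear differential equations on one compact Riemann surface $X$. We show that a holomorphic oper and an antiholomorphic oper can have the same monodromy only when the second is the complex conjugate of the first.

Assume $X$ has genus $g\geq 2$ and let $G$ be a complex simple group of adjoint type. Write $\rho(D)$ for the monodromy of a $G$-oper $D$ on $X$. These representations fill out a subvariety of half dimension in the character variety of $G$, and so do their complex conjugates. The intersection of the two subvarieties corresponds to the pairs $(D_1,D_2)$ satisfying
\begin{equation}\label{eq:pair}
\rho(D_2)\cong \overline{\rho(D_1)}.
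\end{equation}
An oper $D$ is called \emph{real} if $(D,D)$ is such a pair. Our problem is to decide whether there are any other pairs.

This problem comes from the analytic Langlands correspondence of Teschner \cite{Te} and of Etingof, Frenkel and Kazhdan \cite{EFK1}, \cite{EFK2}. A single-valued joint eigenfunction of the holomorphic and the antiholomorphic quantum Hitchin operators has two opers as its eigenvalues, and these give a solution of (\ref{eq:pair}). The predicted spectrum consists of the real opers only. The conjectures of \cite{EFK1} on square integrability and self-adjointness therefore lead one to expect that (\ref{eq:pair}) forces $D_1=D_2$.

In rank one this follows from Hodge theory, see \cite{EFK1}. For $\PGL_2$, and for projective structures that uniformize the two components of a quasi-Fuchsian group, it follows from Bers' theorem \cite{Be}. Baba \cite{Ba} proves a discreteness theorem for pairs of projective structures on two fixed Riemann surfaces that share their holonomy. Spectral results for second order operators on $\mathbb{P}^1$ with few singular points are contained in \cite{EFK1} and \cite{EFK3}. We know of no answer in the literature for $g\geq 2$, even for $\PGL_2$.

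We prove that (\ref{eq:pair}) implies $D_1=D_2$ for $G=\PGL_n$, for every $n$ and every $X$. The groups of types $B$, $C$ and $G_2$ follow from this. Types $D_m$ with $m\geq 4$, $E$ and $F$ are not covered. No spectral theory is used. From the two operators we build a real function on $X$ whose Laplacian is the squared modulus of an explicit expression, and we apply the maximum principle.

It is also expected that a real oper has monodromy in the split real form of $G$, see \cite{EFK2}. For $\PGL_2$ this holds because the holonomy of a projective structure is never unitary, see \cite{GKM}. We prove it for $\PGL_n$. Projective structures with real holonomy were studied by Faltings \cite{Fa} and Goldman \cite{Go}. Faltings showed, using the positivity of an integral, that they are transversal intersection points of the space of projective structures with the space of real representations. Our identity gives such a positivity in every rank.

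Section \ref{section1} contains the construction of the subharmonic function. The main theorem and its first consequences are in Section \ref{section2}. In Section \ref{section3} we determine the real form and discuss invariant Hermitian forms. Section \ref{section4} is about transversality.

\begin{terminology}
Let $X$ be a compact connected Riemann surface with canonical bundle $K$, let $P\subset X$ be a finite set, possibly empty, and let $L$ be a holomorphic line bundle on $X$. An \emph{operator of order $n$} on $L$ is a differential operator $D:L\rightarrow L\otimes K^n$ that is holomorphic on $X\setminus P$ and has symbol $1$. In a local coordinate $z$ and a local frame of $L$ it reads
\[
D=\partial^n+a_{n-1}\partial^{n-1}+\cdots+a_0,\qquad \partial=\partial/\partial z .
\]
We always require \emph{regular singularities}. This means that at $p\in P$, in a coordinate centered at $p$ and a holomorphic frame of $L$ at $p$, one has $z^nD=\sum_k b_k(z)(z\partial)^k$ with all $b_k$ holomorphic. The roots of $\sum_k b_k(0)\alpha^k$, counted with multiplicity, are the \emph{exponents} of $D$ at $p$.

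Let $\widetilde{X}$ be the universal covering of $X\setminus P$, with deck group $\pi$ acting on the right. We write a basis of the solutions of $D$ on $\widetilde{X}$ as a row vector $y$. The \emph{monodromy} $\rho:\pi\rightarrow \GL_n(\mathbb{C})$ is defined by $\gamma^*y=y\rho(\gamma)$. The \emph{Wronski matrix} $Y$ has rows $y,y',\ldots,y^{(n-1)}$ and is invertible. A bar over a matrix means conjugation of its entries, without transposition.

In case $P=\emptyset$ and $g\geq 2$, fix a line bundle $\kappa$ with $\kappa^2=K$. An \emph{$\SL_n$-oper} is an operator of order $n\geq 2$ on $L=\kappa^{1-n}$ having $a_{n-1}=0$ in the frames $(dz)^{(1-n)/2}$. Its monodromy lies in $\SL_n(\mathbb{C})$, and the composite map to $\PGL_n(\mathbb{C})$ is its \emph{projective monodromy}. These operators are in bijection with the $\PGL_n$-opers of Beilinson and Drinfeld \cite{BD1}. For $n=2$ they are the projective structures on $X$. We write $D^*$ for $(-1)^n$ times the formal adjoint of $D$. It is again an $\SL_n$-oper, and its monodromy is the contragredient $\rho^*$ of $\rho$.
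\end{terminology}

\section{Constructions}\label{section1}

In this section $D_1$ and $D_2$ are operators of order $n$ on the same line bundle $L$. For $j=1,2$ we choose a basis of solutions $y_j$ of $D_j$, with Wronski matrix $Y_j$ and monodromy $\rho_j$.

\subsection{The comparison matrix}

A change of the coordinate or of the frame multiplies $Y_1$ and $Y_2$ on the left by one and the same matrix. Hence
\[
A=Y_1^{-1}Y_2
\]
is a well-defined holomorphic map $\widetilde{X}\rightarrow \GL_n(\mathbb{C})$. It satisfies
\begin{equation}\label{eq:equivariance}
\gamma^*A=\rho_1(\gamma)^{-1}A\,\rho_2(\gamma)\qquad (\gamma\in\pi).
\end{equation}
For two projective structures, $A$ is the osculating M\"obius transformation, as in \cite{Th}.

Let $e$ be the column $(0,\ldots,0,1)^T$. In a local coordinate and frame we define a column $v$ and a row $w$ by
\[
v=Y_1^{-1}e,\qquad w=(D_1-D_2)y_2 .
\]

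\begin{lemma}\label{lemma1}
One has $A'=vw$. In particular $A'$ has rank at most $1$.
\end{lemma}

\begin{proof}
We have $Y_j'=C_jY_j$, where $C_j$ is the companion matrix of $D_j$. Its first $n-1$ rows have ones just above the diagonal and zeros elsewhere, and its last row is $-(a_0,\ldots,a_{n-1})$. So $C_2-C_1=eq$, where $q$ is the row of coefficients of $D_1-D_2$. It follows that
\[
A'=Y_1^{-1}(C_2-C_1)Y_2=(Y_1^{-1}e)(qY_2)=vw. \qedhere
\]
\end{proof}

\begin{lemma}\label{lemma2}
Let $Y$ be a Wronski matrix of an operator of order $n$ on a coordinate disc $U\subset X\setminus P$, and let $v=Y^{-1}e$. Let $w$ be a holomorphic row vector on $U$ such that the scalar function $w\overline{v}$ vanishes on $U$. Then $w=0$.
\end{lemma}

\begin{proof}
The function $w(z)\overline{v(\zeta)}$ is holomorphic in $z$ and antiholomorphic in $\zeta$, and it vanishes for $\zeta=z$. All its Taylor coefficients at a point of the diagonal are therefore zero, so it vanishes on $U\times U$. It remains to see that the values of $v$ span $\mathbb{C}^n$.

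Let $c$ be a constant row with $cv=0$ on $U$, and put $r=cY^{-1}=(r_0,\ldots,r_{n-1})$. Then $r_{n-1}=0$. With $C$ the companion matrix we have $r'=-rC$, which gives
\[
r_k'=-r_{k-1}+a_kr_{n-1}=-r_{k-1}\qquad (1\leq k\leq n-1).
\]
By descending induction $r=0$, hence $c=0$.
\end{proof}

\subsection{The trace function}

On $\widetilde{X}$ we consider
\[
u=\tr\bigl(A\overline{A}\bigr).
\]
This function is real, because $\tr(\overline{A}A)=\tr(A\overline{A})$. It is not a norm, and it may take negative values.

\begin{proposition}\label{proposition3}
One has
\begin{equation}\label{eq:identity}
\partial\overline{\partial}u=|w\overline{v}|^2,
\end{equation}
so $u$ is subharmonic. In case $\rho_2=\eta\,\overline{\rho_1}$ for a character $\eta:\pi\rightarrow \mathbb{C}^*$ with $|\eta|=1$, the function $u$ descends to $X\setminus P$.
\end{proposition}

\begin{proof}
Since $A$ is holomorphic, Lemma \ref{lemma1} gives
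\[
\partial\overline{\partial}u=\tr\bigl(A'\,\overline{A'}\bigr)=\tr(v\,w\,\overline{v}\,\overline{w})=(w\overline{v})(\overline{w}v)=|w\overline{v}|^2 .
\]
For the second statement write $M=\rho_1(\gamma)$. By (\ref{eq:equivariance}) we have $\gamma^*A=\eta(\gamma)M^{-1}A\overline{M}$. Therefore
\[
\gamma^*\bigl(A\overline{A}\bigr)=|\eta(\gamma)|^2\,M^{-1}A\overline{M}\;\overline{M}^{\,-1}\overline{A}M=M^{-1}A\overline{A}M ,
\]
and the trace is unchanged.
\end{proof}

\subsection{The singular points}

\begin{definition}\label{definition4}
We say $D_1$ and $D_2$ have \emph{matching exponents} if at each $p\in P$
\begin{itemize}
\item $D_1$ and $D_2$ have the same exponents,
\item any two of those exponents $\alpha,\beta$ satisfy $|\re \alpha-\re\beta|<1$.
\end{itemize}
\end{definition}

The condition is empty for $P=\emptyset$. It also holds when, at each $p$, all exponents of both operators are equal to one number. Up to a scalar this is the case of unipotent local monodromy, which is the parabolic setting of \cite{EFK3}.

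\begin{lemma}\label{lemma5}
Assume $D_1$ and $D_2$ have matching exponents, and let $z$ be a coordinate centered at $p\in P$. Then every branch of $A$ on the sector $0\leq \arg z\leq 2\pi$ is bounded as $z\rightarrow 0$.
\end{lemma}

\begin{proof}
Let $Z_j$ be the matrix with rows $(z\partial)^ky_j$, $0\leq k<n$. It equals $TY_j$ for an invertible matrix $T$ not depending on $j$, so $A=Z_1^{-1}Z_2$. We have $zZ_j'=(R+O(z))Z_j$. Here $R$ is the companion matrix of the indicial polynomial, which is the same for both $j$.

No two eigenvalues of $R$ differ by a nonzero integer. By the local theory of regular singular points \cite[Chapter 4]{CL} this implies $Z_j=H_j(z)z^RB_j$, with $B_j$ constant and invertible, $H_j$ holomorphic and $H_j(0)=I$. Hence
\[
A=B_1^{-1}z^{-R}\bigl(I+O(z)\bigr)z^RB_2 .
\]
Let $\delta<1$ be the largest difference of the real parts of two exponents. On the sector we have $\|z^{-R}\|\,\|z^R\|=O\bigl(|z|^{-\delta}|\log z|^{2n-2}\bigr)$. So $A$ tends to $B_1^{-1}B_2$.
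\end{proof}

\section{Operators having conjugate monodromy}\label{section2}

\begin{theorem}\label{theorem6}
Let $D_1$ and $D_2$ be operators of order $n$ on $L$ having matching exponents. Assume $\rho_2\cong\eta\otimes\overline{\rho_1}$ for a character $\eta$ with $|\eta|=1$. Then $D_1=D_2$.
\end{theorem}

\begin{proof}
Choose the basis $y_2$ such that $\rho_2=\eta\,\overline{\rho_1}$. By Proposition \ref{proposition3}, $u$ is a subharmonic function on $X\setminus P$. By Lemma \ref{lemma5} it is bounded, so it extends to a subharmonic function on $X$. As $X$ is compact, $u$ is constant.

Now (\ref{eq:identity}) gives $w\overline{v}=0$, and Lemma \ref{lemma2} gives $w=0$. But $w=qY_2$, where $q$ is the row of coefficients of $D_1-D_2$ and $Y_2$ is invertible. Hence $D_1=D_2$.
\end{proof}

\begin{example}\label{example7}
Some bound on the exponents is needed. For $a\in\mathbb{C}\setminus\mathbb{R}$ consider the functions of \cite[Example 3.6]{Sh},
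\[
f_1=\frac{z^2(z-3\overline{a})}{z-a},\qquad f_2=\frac{z^2(z-3a)}{z-\overline{a}} .
\]
They have the same four simple critical points: $0$, $\infty$ and the roots of $z^2-3(\re a)z+3|a|^2$. Let $P$ be this set. The numerator and the denominator of $f_j$ span the solutions of an operator $D_j$ of order $2$ on $\mathcal{O}_{\mathbb{P}^1}(3)$. Both operators have trivial monodromy and have exponents $0,2$ at every point of $P$. They are different, since $z-a$ is a solution of $D_1$ and not of $D_2$.
\end{example}

From now on $P=\emptyset$ and $g\geq 2$. Conjugation on a complex adjoint group is taken with respect to its split real form.

\begin{theorem}\label{theorem8}
Let $G$ be a complex simple adjoint group of type $A$, $B$, $C$ or $G_2$. Let $D_1$ and $D_2$ be $G$-opers on $X$ such that $\rho(D_2)$ and $\overline{\rho(D_1)}$ are conjugate under $G$. Then $D_1=D_2$. In particular this oper is real.
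\end{theorem}

\begin{proof}
First let $G=\PGL_n$, and view $D_1$, $D_2$ as $\SL_n$-opers. By assumption $\rho_2\cong\eta\otimes\overline{\rho_1}$ for some character $\eta$. Taking determinants we find $\eta^n=1$, so Theorem \ref{theorem6} applies.

For the other groups we use the standard embeddings
\[
\mathrm{SO}_{2m+1}\subset\PGL_{2m+1},\qquad \mathrm{PSp}_{2m}\subset\PGL_{2m},\qquad G_2\subset\PGL_7 .
\]
They are defined over $\mathbb{R}$ for the split forms. In each case a principal $\PGL_2$ of $G$ is also principal in the ambient group $\PGL_n$.

We recall the description of opers in \cite[Section 3.1]{BD2}. Let $N$ be the principal nilpotent element in the Borel subalgebra of this $\PGL_2$, and fix a $\PGL_2$-oper on $X$. Every $G$-oper arises in exactly one way from the induced $G$-oper by adding a holomorphic $1$-form with values in the bundle associated with the centralizer $\mathfrak{g}^N$. Since $\mathfrak{g}^N\subset\mathfrak{sl}_n^N$, the embedding induces an injection from $G$-opers to $\PGL_n$-opers, and it respects monodromy. So the statement follows from the first case.
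\end{proof}

For $n=2$ this reads as follows. We write $\overline{X}$ for the surface $X$ with the conjugate complex structure.

\begin{corollary}\label{corollary9}
If a projective structure on $X$ and a projective structure on $\overline{X}$ have the same holonomy, then each one is obtained from the other by conjugating its charts.
\end{corollary}

\begin{proof}
Conjugate the charts of the second structure. This gives a projective structure on $X$ whose holonomy is the complex conjugate of the holonomy of the first one. Now apply Theorem \ref{theorem8}.
\end{proof}

\begin{remark}\label{remark10}
In contrast with the case covered by \cite{Be}, the holonomy in Corollary \ref{corollary9} need not be discrete or faithful, and the developing maps need not be injective. For the pair $X$, $\overline{X}$ the corollary identifies the intersection of holonomy varieties considered in \cite{Ba}: it consists of the holonomies of the real projective structures on $X$.
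\end{remark}

\begin{remark}\label{remark11}
The form $M\mapsto\tr(M\overline{M})$ is indefinite for $n\geq 2$. Our proof works because this form is nonnegative on matrices of rank one. For the types $D_m$ ($m\geq4$), $E$ and $F$, no nontrivial representation stays irreducible under the principal $\SL_2$. So we have no substitute for Lemma \ref{lemma1}, and we make no claim for those groups.
\end{remark}

\section{The real form of the monodromy}\label{section3}

An irreducible representation that is isomorphic to its complex conjugate is either real or quaternionic. We show that the second case does not occur for opers. We need the following well-known fact.

\begin{lemma}\label{lemma12}
The monodromy of an $\SL_n$-oper is irreducible.
\end{lemma}

\begin{proof}
Assume there is an invariant space of solutions of dimension $k$ with $0<k<n$. Its Wronskian is a nonzero holomorphic section of $L^k\otimes K^{k(k-1)/2}$ twisted by a flat line bundle. This bundle has degree $k(k-n)(g-1)<0$, a contradiction.
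\end{proof}

\begin{theorem}\label{theorem13}
Let $D$ be an $\SL_n$-oper whose monodromy satisfies $\rho\cong\eta\otimes\overline{\rho}$ for a character $\eta$. Then there is a basis of solutions in which $\rho=\eta\,\overline{\rho}$. In this basis the projective monodromy lies in $\PGL_n(\mathbb{R})$, and in case $\eta=1$ the monodromy lies in $\SL_n(\mathbb{R})$.
\end{theorem}

\begin{proof}
Again $\eta^n=1$. Choose an invertible $B$ with $\rho B=\eta B\overline{\rho}$. Then $B\overline{B}$ commutes with $\rho$, so by Lemma \ref{lemma12} it is a scalar. This scalar is real, since then $B\overline{B}=\overline{B}B$. After rescaling $B$ we have $B\overline{B}=\pm I$.

In case $B\overline{B}=I$, Hilbert's Theorem 90 gives $B=S\overline{S}^{\,-1}$ for some invertible $S$. The basis $yS$ then has the required property. Note that a matrix $M$ with $M=\eta\overline{M}$ and $|\eta|=1$ is a scalar multiple of a real matrix.

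Assume $B\overline{B}=-I$. Taking determinants we see that $n$ is even, say $n=2m$. On row vectors define $j(x)=\overline{x}B^{-1}$. This map is antilinear, and it satisfies $j^2=-1$ and $j(x\rho)=\eta^{-1}j(x)\rho$. In a local coordinate, with the frame $(dz)^{(1-n)/2}$, put
\[
\Phi=\det\bigl(y,\,jy,\,y',\,jy',\ldots,y^{(m-1)},\,jy^{(m-1)}\bigr).
\]
We derive a contradiction from three properties of $\Phi$.

First, $\Phi$ does not vanish on any disc. Otherwise, as in Lemma \ref{lemma2}, the determinant still vanishes when the vectors $jy^{(k)}$ are evaluated at a fixed point $\zeta$ and the vectors $y^{(k)}$ at a variable point $z$. The fixed vectors span a space of dimension $m$. Let the columns $c_1,\ldots,c_m$ be a basis of its annihilator. The determinant is then a nonzero constant times the Wronskian of $yc_1,\ldots,yc_m$. Those solutions are linearly independent, so their Wronskian is not identically zero.

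Second, $\log|\Phi|$ is subharmonic. It is enough to check this at a point where $\Phi\neq0$. Write $x=y^{(m-1)}$. Let $[s,t]$ be the determinant defining $\Phi$ with its last two rows replaced by $s$ and $t$. The rows $y^{(k)}$ are holomorphic and the rows $jy^{(k)}$ are antiholomorphic, hence
\[
\Phi=[x,jx],\quad \partial\Phi=[x',jx],\quad \overline{\partial}\Phi=[x,jx'],\quad \partial\overline{\partial}\Phi=[x',jx'] .
\]
The first $2m-2$ rows span a $j$-invariant space. Modulo this space we can write $x'\equiv\alpha x+\beta jx$, and then $jx'\equiv\overline{\alpha}jx-\overline{\beta}x$. It follows that
\[
\partial\Phi=\alpha\Phi,\qquad \overline{\partial}\Phi=\overline{\alpha}\Phi,\qquad \partial\overline{\partial}\Phi=(|\alpha|^2+|\beta|^2)\Phi .
\]
So $\partial\overline{\partial}\log|\Phi|=|\beta|^2\geq0$.

Third, $|\Phi|\,|dz|^{-m^2}$ is globally defined on $X$. Indeed, a deck transformation multiplies $\Phi$ by $\eta^{-m}\det\rho$, which has modulus $1$. Under a change of coordinate the derivatives $y^{(k)}$ transform by a triangular matrix, with weight $k+(1-n)/2$ on the diagonal. The weight of $|\Phi|$ is therefore
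\[
2\sum_{k=0}^{m-1}\Bigl(k+\frac{1-2m}{2}\Bigr)=-m^2 .
\]

Now take a nonzero holomorphic $1$-form $\varphi\,dz$ on $X$. Then $\psi=|\Phi|\,|\varphi|^{m^2}$ is a continuous function on $X$, not identically zero, and $\log\psi$ is subharmonic. So $\psi$ is a nonzero constant. But the $1$-form has a zero because $g\geq2$. This is a contradiction.
\end{proof}

In \cite{EFK2} the eigenvalues of Hecke operators for $\PGL_n$ are described as single-valued solutions of a holomorphic and an antiholomorphic oper equation. Our two theorems determine for which pairs of equations such a solution can exist.

\begin{corollary}\label{corollary14}
Let $D_1$ and $D_2$ be $\SL_n$-opers. The system
\[
D_1\Psi=0,\qquad \overline{D_2}\,\Psi=0
\]
has a nonzero solution among the smooth sections $\Psi$ of $L\otimes\overline{L}$ on $X$ if and only if $D_2=D_1^*$ and the monodromy of $D_1$ is conjugate into $\SL_n(\mathbb{R})$.
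\end{corollary}

\begin{proof}
A local solution is determined by the values of $\partial^a\overline{\partial}^{\,b}\Psi$, $0\leq a,b<n$, at one point. Hence the solutions on $\widetilde{X}$ are the sections $y_1M\overline{y_2}^{\,T}$ with $M$ a constant matrix. Such a section descends to $X$ if and only if $\rho_1M\overline{\rho_2}^{\,T}=M$. By Lemma \ref{lemma12}, a nonzero $M$ with this property exists if and only if $\rho_2^*\cong\overline{\rho_1}$.

If this holds, Theorem \ref{theorem6} applied to $D_1$ and $D_2^*$ gives $D_2^*=D_1$. Then $\rho_1\cong\overline{\rho_1}$, and Theorem \ref{theorem13} shows that $\rho_1$ is real. Conversely, if $D_2=D_1^*$ and $\rho_1$ is real, then $\rho_2^*\cong\rho_1\cong\overline{\rho_1}$.
\end{proof}

\begin{corollary}\label{corollary15}
If the monodromy of an $\SL_n$-oper $D$ preserves a nonzero Hermitian form, then $D=D^*$ and the monodromy is conjugate into $\SL_n(\mathbb{R})$.
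\end{corollary}

\begin{proof}
An invariant form is a nonzero matrix $M$ with $\rho M\overline{\rho}^{\,T}=M$. Apply Corollary \ref{corollary14} with $D_1=D_2=D$.
\end{proof}

In particular, for $n\geq3$ the monodromy group of an oper is never a Zariski dense subgroup of a group $\mathrm{SU}(p,q)$ with $p+q=n$, since it would also preserve a nonzero bilinear form.

\section{Transversality}\label{section4}

We finish with the infinitesimal form of Theorem \ref{theorem8}. Let $D$ be an $\SL_n$-oper whose projective monodromy is real. By Theorem \ref{theorem13} we can assume $\rho=\eta\,\overline{\rho}$. Then complex conjugation of matrices commutes with the adjoint action of $\rho$. So it acts on
\[
H=H^1(\pi,\mathfrak{sl}_n(\mathbb{C})),
\]
the tangent space of the character variety at $\rho$. By Lemma \ref{lemma12} and the Euler characteristic, $\dim H=2(n^2-1)(g-1)$.

We represent elements of $H$ by closed $\mathfrak{sl}_n(\mathbb{C})$-valued $1$-forms $\theta$ on $\widetilde{X}$ satisfying $\gamma^*\theta=\rho(\gamma)^{-1}\theta\rho(\gamma)$. By Stokes' theorem,
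\[
h(\theta_1,\theta_2)=i\int_X\tr\bigl(\theta_1\wedge\overline{\theta_2}\bigr)
\]
defines a Hermitian form on $H$. It satisfies $h(\overline{\theta},\overline{\theta})=-h(\theta,\theta)$.

The $\SL_n$-opers form an affine space over the space of holomorphic differential operators $Q:L\rightarrow L\otimes K^n$ of order at most $n-2$. Its dimension is $\sum_{k=2}^n h^0(K^k)=(n^2-1)(g-1)$. Let $T\subset H$ be the image of the differential of the monodromy map at $D$.

\begin{theorem}\label{theorem16}
The form $h$ is positive definite on $T$, and $H=T\oplus\overline{T}$. So the monodromies of $\PGL_n$-opers and their complex conjugates meet only at real opers, and there they meet transversally.
\end{theorem}

\begin{proof}
Let $Q\neq0$ and put $D_t=D-tQ$. Choose bases of solutions $y_t$ depending holomorphically on $t$, with $y_0=y$. Let $Y_t$ be their Wronski matrices and $\rho_t$ their monodromies, and let $\xi$ be the derivative of $Y_0^{-1}Y_t$ at $t=0$. Differentiating (\ref{eq:equivariance}) gives
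\[
\gamma^*\xi=\rho(\gamma)^{-1}\xi\rho(\gamma)+\rho(\gamma)^{-1}\dot{\rho}(\gamma).
\]
Hence $\theta=d\xi$ represents the image of $Q$ in $H$.

Differentiating the formula of Lemma \ref{lemma1} gives $\theta=vw\,dz$, with $v=Y_0^{-1}e$ and $w=Qy\neq0$. As in Proposition \ref{proposition3} we find
\[
h(\theta,\theta)=\int_X|w\overline{v}|^2\;i\,dz\wedge d\overline{z},
\]
and this is positive by Lemma \ref{lemma2}. So the differential is injective, $h$ is positive definite on $T$, and $h$ is negative definite on $\overline{T}$. It follows that $T\cap\overline{T}=0$ and $\dim T=\frac12\dim H$, hence $H=T\oplus\overline{T}$. The last statement follows from this and Theorem \ref{theorem8}.
\end{proof}

\begin{remark}\label{remark17}
For $n=2$ the transversality is due to Faltings \cite{Fa}, and so is the idea of deducing it from the definiteness of a pairing on $T$. What makes the argument work for all $n$ is that the classes in $T$ are represented by forms of rank one.
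\end{remark}

\begin{thebibliography}{99}

\bibitem{Ba} S. Baba, \emph{Bers' simultaneous uniformization and the intersection of Poincar\'e holonomy varieties}, Geom. Funct. Anal. 33 (2023).

\bibitem{BD1} A. Beilinson and V. Drinfeld, \emph{Opers}, arXiv:math/0501398.

\bibitem{BD2} A. Beilinson and V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem{Be} L. Bers, \emph{Simultaneous uniformization}, Bull. Amer. Math. Soc. 66 (1960).

\bibitem{CL} E. A. Coddington and N. Levinson, \emph{Theory of ordinary differential equations}, McGraw-Hill, 1955.

\bibitem{EFK1} P. Etingof, E. Frenkel and D. Kazhdan, \emph{An analytic version of the Langlands correspondence for complex curves}, arXiv:1908.09677.

\bibitem{EFK2} P. Etingof, E. Frenkel and D. Kazhdan, \emph{Hecke operators and analytic Langlands correspondence for curves over local fields}, Duke Math. J. 172 (2023).

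\bibitem{EFK3} P. Etingof, E. Frenkel and D. Kazhdan, \emph{Analytic Langlands correspondence for $\PGL_2$ on $\mathbb{P}^1$ with parabolic structures over local fields}, Geom. Funct. Anal. 32 (2022).

\bibitem{Fa} G. Faltings, \emph{Real projective structures on Riemann surfaces}, Compositio Math. 48 (1983).

\bibitem{GKM} D. Gallo, M. Kapovich and A. Marden, \emph{The monodromy groups of Schwarzian equations on closed Riemann surfaces}, Ann. of Math. 151 (2000).

\bibitem{Go} W. M. Goldman, \emph{Projective structures with Fuchsian holonomy}, J. Differential Geom. 25 (1987).

\bibitem{Sh} B. Shapiro, \emph{Total reality of meromorphic functions in positive genus}, arXiv:2612.44853.

\bibitem{Te} J. Teschner, \emph{Quantisation conditions of the quantum Hitchin system and the real geometric Langlands correspondence}, arXiv:1707.07873.

\bibitem{Th} W. P. Thurston, \emph{Zippers and univalent functions}, in: The Bieberbach conjecture, Math. Surveys Monogr. 21, Amer. Math. Soc., 1986.

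\end{thebibliography}

\end{document}
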